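\documentclass[12pt]{amsart}
\usepackage[margin=30mm]{geometry}
\usepackage{amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\la}{\lambda}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ch}{\mathrm{ch}}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\numberwithin{equation}{section}

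\begin{document}

\title[Transfer matrices and quantum cohomology]
{Transfer matrices generate the equivariant quantum cohomology of Nakajima varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Maulik and Okounkov that, for every quiver, the Baxter subalgebra of the Yangian acts on the equivariant cohomology of a Nakajima variety as the algebra of quantum multiplication. The conjecture was known to hold when divisors generate the quantum ring, and Maulik and Okounkov asked whether they always do. We show that they do not, by a $12$-dimensional example of type $E_8$.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the torus equivariant quantum cohomology of Nakajima quiver varieties. Our aim is to identify this ring, for an arbitrary quiver, with the algebra generated by the transfer matrices of a quantum integrable system.

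Fix a finite quiver with vertex set $I$; loops and multiple edges are allowed. Two vectors $v,w\in\N^I$ determine a smooth symplectic variety $X=\cM(v,w)$, which carries tautological bundles $\cV_i$ $(i\in I)$ and an action of a torus $T$, see \S\ref{ss:nak}. Cotangent bundles of partial flag manifolds of type A and Hilbert schemes of points in the plane are examples. Put
\[
S=H_T^*(pt;\Q),\qquad H(v,w)=H_T^*(\cM(v,w);\Q),\qquad H(w)=\bigoplus_v H(v,w).
\]
The small equivariant quantum cohomology ring $QH_T^*(X)$ is the $S[[q]]$-module $H(v,w)[[q]]$, where $q=(q_i)_{i\in I}$, with the product $*$ defined by the $3$-point, genus $0$ Gromov--Witten invariants. We always use the sign convention of \cite{MO}, where $*$ is called the {\em modified} quantum product.

Maulik and Okounkov \cite{MO} constructed solutions $R(\zeta)$ of the Yang--Baxter equation on tensor products of the spaces $H(w)$, and from them a Yangian. They computed the operators of quantum multiplication by divisors, and found them inside a commutative subalgebra of the Yangian, the {\em Baxter subalgebra}. In \cite[Chapter 1]{MO} they conjectured that the Baxter subalgebra is the algebra of quantum multiplication by tautological classes. They also asked whether the divisor operators always have simple joint spectrum, which would imply the conjecture. We prove the conjecture, and we answer the question in the negative.

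\subsection{Statement of results}
Let $\delta_i\in\N^I$ be the $i$th coordinate vector, and let $R(\zeta)$ be the $R$-matrix on $H(\delta_i)\otimes H(w)$. The {\em transfer matrix} is the following partial trace, an operator on $H(v,w)$:
\begin{equation}\label{E:B}
\sB_i(\zeta)=\sum_{d\in\N^I}q^d\,\tr_{H(d,\delta_i)}R(\zeta)
=\sB_i(\infty)-\hbar\sum_{k\ge0}E_{i,k}\,\zeta^{-k-1}.
\end{equation}
Here $\sB_i(\infty)$ is a scalar, and $\hbar\in S$ is, up to sign, the weight of the symplectic form. The {\em Baxter algebra} $\cB(v,w)$ is the $S[[q]]$-algebra of endomorphisms of $H(v,w)[[q]]$ generated by the $E_{i,k}$. By a theorem of McGerty and Nevins \cite{MN} every class on $X$ is tautological, so the conjecture takes the following form.

\begin{thm}\label{thm:main}
Let $X=\cM(v,w)$ be a nonempty Nakajima variety of an arbitrary quiver.

(a) Each $E_{i,k}$ is an operator of quantum multiplication: $E_{i,k}(a)=E_{i,k}(1)*a$ for all $a\in QH_T^*(X)$.

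(b) The map $E\mapsto E(1)$ is an isomorphism of $S[[q]]$-algebras
\[
\cB(v,w)\longrightarrow QH_T^*(X).
\]
The elements $E_{i,k}$ with $1\le k\le v_i$ suffice to generate.
\end{thm}

In particular the $R$-matrix determines all $3$-point, genus $0$ invariants of $X$. The theorem holds without inverting equivariant parameters, and the $T$-fixed points need not be isolated. Our second result shows that it cannot be deduced from a simple spectrum property of divisors.

\begin{thm}\label{thm:E8}
Take a quiver of type $E_8$, numbered as in Bourbaki, and let
\[
w=\delta_6,\qquad v=(6,9,12,18,15,12,8,4).
\]
Then $X=\cM(v,w)$ has dimension $12$, and $QH^*_T(X)$ has a nontrivial $S[[q]]$-algebra automorphism which fixes $H^2_T(X)$ pointwise. Hence divisors do not generate $QH_T^*(X)$, even over the fraction field of $S[[q]]$, and their joint spectrum is not simple.
\end{thm}

\subsection{Related work and idea of proof}
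The correspondence between quantum cohomology and integrable spin chains was predicted by Nekrasov and Shatashvili \cite{NS}. Divisors generate the localized quantum ring for the Hilbert scheme of the plane, by Okounkov and Pandharipande \cite{OP}, and for its higher rank analogues \cite{MO}, so the conjecture was known there. Cotangent bundles of partial flag manifolds of type A were treated by Gorbounov, Rim\'anyi, Tarasov and Varchenko \cite{GRTV}. There is a parallel theory for $K$-theoretic counts of quasimaps. In it, quantum tautological classes were identified with Baxter operators in type A \cite{PSZ,KPSZ}, and Aganagic and Okounkov \cite{AO} constructed Bethe eigenfunctions for all quivers. To our knowledge, neither Theorem \ref{thm:main} for general quivers nor an example as in Theorem \ref{thm:E8} has appeared before.

Our strategy comes from the paper \cite{IMN} of Ikeda, Mihalcea and Naruse. They identify the equivariant quantum ring of a maximal isotropic Grassmannian with an explicit algebra by finding a basis and checking a single multiplication, the Chevalley rule. This suffices by a theorem of Mihalcea \cite{Mi}. The underlying reason is that the equivariant parameters separate the diagonal entries of the Chevalley operator, so that one explicitly known operator generates the localized ring; see also \cite{CKS}.

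By Theorem \ref{thm:E8}, a Nakajima variety may have too few equivariant parameters for this argument. We therefore create more, by embedding $X$ as a torus fixed component in $Y=\cM(v,w'+w)$ with $w'$ large. Each new parameter comes with a Seidel class on $Y$. Multiplication by this class is known from \cite{MO}, and it commutes with the transfer matrices. We show that the Seidel classes generate the quotient of the quantum ring of $Y$ which belongs to $X$. The transfer matrices must then act on this quotient by multiplications. Finally we send the new parameters to infinity. A recursion given by the Chevalley rule shows that the limit exists and that it is $QH_T^*(X)$, with its standard identification with $H(v,w)[[q]]$.

Two further ideas are borrowed. Enlarging the framing and degenerating it again is a device used in \cite{MO,Sm,AO}. Obtaining a map of quantum rings from localization goes back to Givental \cite{Gi1} and Brown \cite{Br}; we use it in the manner of Iritani and Koto \cite{IK,Ir2}.

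\subsection{Organization}
Sections \ref{sec:R} and \ref{sec:QH} state the results of \cite{MO} that we need and draw some first consequences. Section \ref{sec:compare} compares the quantum rings of $X$ and $Y$. Theorem \ref{thm:main} is proved in Section \ref{sec:proof}, and Theorem \ref{thm:E8} in Section \ref{sec:E8}. Appendix \ref{app} contains a localization computation.

\section{$R$-matrices and transfer matrices}\label{sec:R}

This section fixes our conventions for Nakajima varieties and their $R$-matrices. The general reference is \cite[Chapters 2--5]{MO}.

\subsection{Nakajima varieties}\label{ss:nak}
Let $V$ and $W$ be $I$-graded vector spaces of dimensions $v$ and $w$. Consider representations of the doubled quiver on $V$, together with maps $W_i\to V_i$ and $V_i\to W_i$, which satisfy the moment map equations. Such a representation is {\em stable} if the image of $W$ generates $V$. The variety $\cM(v,w)$ is the quotient of the set of stable representations by $\prod GL(V_i)$. It is smooth, symplectic, and projective over an affine variety. The bundles $\cV_i$ are globally generated and $\bigotimes\det\cV_i$ is ample.

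The torus $T$ has three factors. The first is a maximal torus of $\prod GL(W_i)$. The second scales each arrow, and scales its opposite inversely. The third scales the opposite arrows and the maps $V_i\to W_i$ with weight $\hbar$. The fixed locus $\cM(v,w)^T$ is projective, so integrals are defined by localization, with values in the fraction field $\F$ of $S$. Pulling back along a surjection of tori only extends scalars, and we do this without changing notation.

\begin{thm}[\cite{MN}]\label{thm:MN}
The ring $H^*(\cM(v,w);\Q)$ is generated by the Chern classes of the $\cV_i$.
\end{thm}

By the Leray--Hirsch theorem, $H(v,w)$ is then a free $S$-module of finite rank, generated as an $S$-algebra by the equivariant Chern classes of the $\cV_i$.

\subsection{Stable envelopes}\label{ss:stab}
Let $W=W'\oplus W''$ be a $T$-stable graded splitting. Let an additional torus $A=\C^*$ scale $W'$ with weight $y$. Then
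\[
\cM(v,w)^A=\bigsqcup_{v'+v''=v}\cM(v',w')\times\cM(v'',w'').
\]
We regard $q^{v'}$ and $|v'|=\sum v_i'$ as diagonal operators on $H(w')\otimes H(w'')$. The component $Z=\cM(v,w'')$ with $v'=0$ is the {\em vacuum component}. We write $\iota$ and $\pr$ for the inclusion of the corresponding summand and the projection to it. The normal bundle of $Z$ is $N=N_+\oplus N_-$, where
\[
N_+=\hbar\otimes\bigoplus_i\mathrm{Hom}(\cV_i,W_i'),\qquad N_-=\bigoplus_i\mathrm{Hom}(W_i',\cV_i).
\]
Let
\[
\Stab_\pm: \big(H(w')\otimes_S H(w'')\big)[y]\longrightarrow \bigoplus_v H^*_{T\times A}(\cM(v,w))
\]
be the two stable envelopes, with the standard polarization. The sign $+$ refers to the chamber in which $N_+$ is attracting. In this chamber $Z$ is minimal, since its attracting set is the closed subvariety on which $W'\to V$ vanishes.

\begin{prop}[{\cite[Chapters 3 and 4]{MO}}]\label{prop:R}
The maps $\Stab_\pm$ are invertible over $\F(y)$. Put $R(y)=\Stab_-^{-1}\Stab_+$.
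\begin{enumerate}
\item $R(y)$ preserves $v'+v''$, and $R(y)=1+\hbar\sum_{k\ge1}R_ky^{-k}$, where the $R_k$ are defined over $S$.
\item $\Stab_-(x)|_Z=\pm e(N_+)\,\pr(x)$ and $\Stab_+(\iota a)|_Z=\pm e(N_-)\,a$.
\item Let the framing be split into three summands, scaled with weights $y_0,y_1,y_2$, and let $R_{jk}$ be $R(y_j-y_k)$ acting in the factors $j,k$. Then
\[
R_{12}R_{02}R_{01}=R_{01}R_{02}R_{12}.
\]
Moreover $1\otimes\Stab_+$ identifies $R_{02}R_{01}$ with the $R$-matrix between the summand $0$ and the sum of the other two.
\end{enumerate}
\end{prop}

Let $x_{i,1},\dots,x_{i,v_i}$ be the Chern roots of $\cV_i$, and set
\[
\rho_i(y)=\prod_{j=1}^{v_i}\frac{y-x_{i,j}}{y-x_{i,j}+\hbar}.
\]
By (2), the operator $\pr\,R(y)\,\iota$ is the cup product with $\pm e(N_-)/e(N_+)$, and (1) determines the sign. Thus
\begin{equation}\label{E:vac}
\pr\,R(y)\,\iota=\prod_{i\in I}\ \prod_{b}\rho_i(y+b),
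\end{equation}
where $b$ runs over the $T$-weights of $W_i'$.

The torus $A$ acts through a subtorus of $T$. All the objects above are therefore pulled back from $T$-equivariant ones, which are recovered by putting $y=0$.

\subsection{Transfer matrices}
In (\ref{E:B}) the auxiliary framing is a line at the vertex $i$, of total weight $\zeta$. Each coefficient of $\sB_i(\zeta)$ as a series in $q$ is rational in $\zeta$. By Proposition \ref{prop:R}(1), the $E_{i,k}$ are endomorphisms of $H(v,w)[[q]]$. We denote by $\fq$ the ideal generated by the $q_i$.

\begin{lem}\label{lem:classical}
Modulo $\fq$, the operator $\sB_i(\zeta)$ is the cup product with $\rho_i(\zeta)$. The residues of the classes $E_{i,k}(1)$, for $i\in I$ and $1\le k\le v_i$, generate the $S$-algebra $H(v,w)$.
\end{lem}

\begin{proof}
The first statement is (\ref{E:vac}). For the second, let $p_k=\sum_j x_{i,j}^k$. Since
\[
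\log\rho_i(\zeta)=-\sum_{k\ge1}\frac{\zeta^{-k}}{k}\sum_j\big(x_{i,j}^k-(x_{i,j}-\hbar)^k\big),
\]
the coefficient of $\zeta^{-k-1}$ in $(1-\rho_i(\zeta))/\hbar$ is $p_k$ plus a polynomial in $\hbar,p_1,\dots,p_{k-1}$. Now apply Theorem \ref{thm:MN}.
\end{proof}

The {\em qKZ operator} of a splitting $W=W'\oplus W''$ is $\sK=q^{v'}R(y)$. The next lemma is a standard consequence of the Yang--Baxter equation.

\begin{lem}\label{lem:commute}
The operator $\Stab_+^{-1}\,\sB_i(\zeta)\,\Stab_+$ commutes with $\sK$. As $y\to\infty$ it tends to $1\otimes\sB_i(\zeta)$, coefficientwise in $q$.
\end{lem}

\begin{proof}
Number the factors $H(\delta_i)$, $H(w')$, $H(w'')$ by $0,1,2$. Let $G_j$ multiply by $q^d$ on the part of the factor $j$ with dimension vector $d$. By Proposition \ref{prop:R}(3), our operator is $\tr_0(G_0R_{02}R_{01})$, with $R_{02}=R(\zeta)$ and $R_{01}=R(\zeta-y)$. The limit follows from $R(\infty)=1$. Next,
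\begin{align*}
G_1R_{12}\,\tr_0(G_0R_{02}R_{01})&=\tr_0(G_0G_1R_{01}R_{02})\,R_{12}\\
&=\tr_0(R_{01}G_0R_{02})\,G_1R_{12}
=\tr_0(G_0R_{02}R_{01})\,G_1R_{12}.
\end{align*}
The first equality is the Yang--Baxter equation. The second holds because $R_{01}$ commutes with $G_0G_1$. The third holds because the matrix entries of $R_{01}$ and $G_0R_{02}$ with respect to the factor $0$ act on different factors. For fixed $v'+v''$, each coefficient in $q$ is a finite sum.
\end{proof}

\section{Equivariant quantum cohomology of Nakajima varieties}\label{sec:QH}

We now define the quantum ring and recall the two kinds of multiplication operators which are known explicitly.

\subsection{The quantum product and the fundamental solution}\label{ss:fund}
Let $\kappa_X$ be the first Chern class of
\[
\sum_{i\to j}\mathrm{Hom}(\cV_i,\cV_j)+\sum_i\mathrm{Hom}(W_i,\cV_i).
\]
A curve class $\beta$ is counted with the weight
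$\tilde q^{\beta}=(-1)^{\kappa_X\cdot\beta}\prod_i q_i^{c_1(\cV_i)\cdot\beta}$,
which lies in $\fq$ if $\beta$ is effective and nonzero. The big quantum product is defined by
\[
(a*_\tau b,c)=\sum_{n,\beta}\frac{\tilde q^\beta}{n!}\langle a,b,c,\tau,\dots,\tau\rangle_{0,n+3,\beta},
\]
and $*$ is its value at $\tau=0$. The evaluation maps are proper, so $*$ is defined over $S[[q]]$. Adding a multiple of $1$ to $\tau$ does not change $*_\tau$.

Let $\{\phi_\mu\}$ and $\{\phi^\mu\}$ be dual bases. For $t(z)=\sum_{k\ge 0} t_kz^k$ put
\begin{equation}\label{E:J}
J_X(t)=z+t(-z)+\sum_{n,\beta,\mu}\frac{\tilde q^\beta}{n!}
\Big\langle t(\psi),\dots,t(\psi),\frac{\phi_\mu}{z-\psi}\Big\rangle_{0,n+1,\beta}\phi^\mu,
\end{equation}
omitting unstable terms. For $t=\tau$ independent of $z$, the {\em fundamental solution} is the operator $M_X(\tau)a=\partial_aJ_X(\tau)$. It has the form $1+O(z^{-1})$, and by localization its coefficients in $q$ and $\tau$ are rational in $z$. The topological recursion relations and the string equation give
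\begin{equation}\label{E:QDE}
z\,\partial_bM_X(\tau)a=M_X(\tau)(b*_\tau a),\qquad M_X(\tau)1=1+\tau/z+O(z^{-2});
\end{equation}
see e.g.\ \cite[\S2]{Ir1}. Put $\la=\sum_ic_1(\cV_i)$ and $D=\sum_iq_i\,\partial/\partial q_i$. The divisor equation gives
\begin{equation}\label{E:div}
(zD+\la)\,M_X(0)=M_X(0)\,(\la\,*).
\end{equation}

\subsection{The Chevalley rule}
Maulik and Okounkov construct a Lie algebra $\mathfrak g=\bigoplus_\alpha\mathfrak g_\alpha$ which acts on every $H(w)$, with $\mathfrak g_\alpha$ sending $H(v,w)$ to $H(v+\alpha,w)$. The map $\Stab_+$ intertwines $\xi\otimes1+1\otimes\xi$ with $\xi$, for all $\xi\in\mathfrak g$.

\begin{thm}[{\cite[Theorems 10.1.1 and 10.2.1]{MO}}]\label{thm:chev}
The operator
\[
\Stab_+^{-1}\,\la\,\Stab_+-(\la\otimes1+1\otimes\la+y|v'|)
\]
is independent of $y$ and strictly decreases $|v'|$. Moreover
\[
\la\,*=\la+\hbar\sum_{\alpha>0}\frac{|\alpha|\,q^\alpha}{1-q^\alpha}\sum_je_\alpha^{(j)}e_{-\alpha}^{(j)}+(\text{a scalar in }\hbar\,\fq\,\Q[[q]]),
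\]
where $e^{(j)}_{\pm\alpha}$ are dual bases of $\mathfrak g_{\pm\alpha}$ for a suitably normalized invariant form.
\end{thm}

\begin{cor}\label{cor:chev}
We have $\Stab_+^{-1}(\la\,*)\,\Stab_+=y|v'|+C$, where $C=\sum_dC_dq^d$ is independent of $y$, and
\[
\pr\,C\,\iota=(\la\,*_Z)+f(q)
\]
for a scalar $f\in\hbar\,\fq\,\Q[[q]]$. Here $*_Z$ is the quantum product of the vacuum component.
\end{cor}

\begin{proof}
The element $e_{-\alpha}$ kills $H(0,w')$, and $e_\alpha\otimes1$ raises $v'$. So the vacuum block of $e_\alpha e_{-\alpha}$ is the operator $e_\alpha e_{-\alpha}$ of $Z$. Compare the formulas of Theorem \ref{thm:chev} for $\cM(v,w)$ and for $Z$.
\end{proof}

\subsection{Seidel classes}
A cocharacter of $T$ defines a shift operator. When the loop rotation parameter is set to zero, this operator becomes quantum multiplication by the Seidel class of the cocharacter; see \cite{Se} and \cite[Chapter 8]{MO}. The cocharacter scaling $W'$ is minuscule, and its shift operator is computed in \cite[Theorem 9.3.1]{MO}. Up to a scalar normalization, the result is as follows.

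\begin{thm}[\cite{MO}]\label{thm:seidel}
For every splitting $W=W'\oplus W''$ there is a class $s$ in the localized ring $\big(H^*_{T\times A}(\cM(v,w))\otimes\F(y)\big)[[q]]$ such that
\[
\Stab_+^{-1}\,(s\,*)\,\Stab_+=\sK=q^{v'}R(y).
\]
\end{thm}

\begin{cor}\label{cor:seidel}
The operator $s\,*$ commutes with every $\sB_i(\zeta)$. Modulo $\fq$, the restriction $s|_Z$ is the class (\ref{E:vac}).
\end{cor}

\begin{proof}
The first claim follows from Lemma \ref{lem:commute}. For the second, reduce the identity $s*\Stab_-(\iota1)=\Stab_+(\iota1)$ modulo $\fq$, restrict it to $Z$, and use Proposition \ref{prop:R}(2).
\end{proof}

\begin{example}
Take one vertex and no edges, with $v=1$ and $w=2$, so that $X=T^*\mathbb P^1$. Let $W$ have weights $y$ and $0$, and put $x=c_1(\cV)$. The quantum relation is
\[
x*(x-y)=q\,(x-\hbar)*(x-y-\hbar).
\]
The components $v'=0$ and $v'=1$ are sent by $\Stab_+$ to $x-y$ and $x-\hbar$, and by $\Stab_-$ to $x-y-\hbar$ and $x$. With products and quotients taken in the quantum ring, $s=(x-y)/(x-y-\hbar)$, and the transfer matrix is multiplication by
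\[
\frac{\zeta-x}{\zeta-x+\hbar}+q\,\frac{\zeta(\zeta-y)}{(\zeta+\hbar)(\zeta-y+\hbar)}\cdot\frac{\zeta-x+2\hbar}{\zeta-x+\hbar}.
\]
\end{example}

\section{Enlarging the framing}\label{sec:compare}

In this section we fix $X=\cM(v,w)$ and $w'\in\N^I$, and we relate the quantum ring of $X$ to that of $Y=\cM(v,w'+w)$.

\subsection{Notation and statement}
Let $T$ now be the torus of $Y$, and let $A$ scale $W'$ with weight $u$. Then $X$ is the vacuum component of $Y^A$. Put
\[
\K=\F(\zeta),\qquad \LL=\K((u^{-1})),\qquad \Lambda=\LL[[q]],
\]
and
\[
H=H(v,w)\otimes\Lambda,\qquad
\cH=\bigoplus_{v'+v''=v}H(v',w')\otimes H(v'',w)\otimes\Lambda .
\]
We identify $\cH$ with $H^*_{T\times A}(Y)\otimes\Lambda$ by $\Stab_+$. In this way $\cH$ becomes a ring under the quantum product $*_Y$.

Both $H$ and $\cH$ have bases defined over $\K$. A vector or an operator is {\em regular} if its coordinates in such bases contain no positive powers of $u$. It is $O(u^{-1})$ if they contain only negative powers.

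Let $r$ be the rank of $N_+$. By Proposition \ref{prop:R} there is a sign $\epsilon$ such that the map $m_0(x)=\epsilon u^{-r}x|_X$ from $\cH$ to $H$ satisfies
\begin{equation}\label{E:m0}
m_0=u^{-r}e(N_+)\,\pr\,R(u)=\pr+O(u^{-1}).
\end{equation}

\begin{prop}\label{prop:compare}
There are a commutative $\Lambda$-algebra structure $\circ$ on $H$ with unit $1$, and two $\Lambda$-linear maps $\cH\to H$, denoted $\Psi$ and $b\mapsto\bar b$, with the following properties.
\begin{enumerate}
\item $\Psi(b*_Yx)=\bar b\circ\Psi(x)$ for all $b,x\in\cH$.
\item Modulo $\fq$, the product $\circ$ is the cup product, $\bar b\equiv b|_X$, and $\Psi\equiv m_0$.
\item $\Psi=\pr+O(u^{-1})$, and $a\circ a'=a*_Xa'+O(u^{-1})$ for $a,a'\in H(v,w)$.
\end{enumerate}
\end{prop}

Properties (1) and (2) come from localization, and (3) comes from the Chevalley rule.

\subsection{Construction of $\Psi$}
The {\em twisted} invariants of $X$ are obtained by inserting $1/e(R\pi_*f^*N)$ in its Gromov--Witten integrals, where $(\pi,f)$ is the universal stable map. The twisted pairing is $\int_Xab/e(N)$, and curves are weighted using $\kappa_Y$. Let $*^N_\tau$, $J^N$ and $M^N$ be the resulting analogues of the objects in \S\ref{ss:fund}. The twisted invariants satisfy the string and dilaton equations and the topological recursion relations \cite{CCIT}. In particular (\ref{E:QDE}) holds for them.

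The bundles $N_\pm$ have $A$-weights $\pm u$ and opposite degrees on every curve. By Riemann--Roch, in the class $\beta$ we have
\[
e(R\pi_*f^*N)=(-u^2)^r(-1)^{c_1(N_-)\cdot\beta}\big(1+O(u^{-1})\big).
\]
Also $\kappa_Y|_X=\kappa_X+c_1(N_-)$. Multiply the twisted invariants and the pairing by $(-u^2)^r$; this does not change $*_\tau^N$, $J^N$ or $M^N$. The two signs cancel, and we conclude that
\begin{equation}\label{E:tw}
\begin{gathered}
\text{the twisted theory is defined over $\K[[u^{-1}]]$,}\\
\text{and at $u=\infty$ it is the theory of $X$ from \S\ref{ss:fund}.}
\end{gathered}
\end{equation}

We expand rational functions of $u$ and $z$ first at $u=\infty$, and then at $z=\infty$. Thus we work in the ring
\[
\cR=\K((z^{-1}))((u^{-1}))[[q]]=\cR_+\oplus\cR_-.
\]
Here $\cR_+=\K[z]((u^{-1}))[[q]]$, and $\cR_-$ consists of the series containing only negative powers of $z$. Let $\tau$ be a formal variable in $\cH$. The next lemma is the localization argument of \cite{Gi1,Br}; we prove it in the present setting in Appendix \ref{app}.

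\begin{lem}\label{lem:loc}
There is $t\in H\otimes_\Lambda\cR_+[[\tau]]$, with $t\equiv\tau|_X$ modulo $\fq$, such that $J_Y(\tau)|_X=J^N(t)$.
\end{lem}

We combine it with Givental's description of the tangent spaces to the Lagrangian cone. This description is a formal consequence of the string, dilaton and topological recursion equations.

\begin{thm}[{\cite[Theorem 1]{Gi2}; see also \cite[Appendix B]{CCIT}}]\label{thm:cone}
Regard the coordinates of $t_0,t_1,\dots$ as formal variables. There is a cohomology valued series $\sigma(t)$, equal to $t_0$ when $t_1=t_2=\dots=0$, such that every first partial derivative of $J^N(t)$ has the form $M^N(\sigma(t))\,p(z)$ with $p$ polynomial in $z$.
\end{thm}

We may substitute the series $t$ of Lemma \ref{lem:loc} in this theorem. Indeed, by (\ref{E:tw}) all the series in the theorem have coefficients in $\K[[u^{-1}]]$. A given monomial in $q$ and $\tau$ involves only boundedly many insertions of $t$, and its coefficient in $t_k$ tends to $0$ in $\LL$ as $k\to\infty$.

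Put $m(\tau)x=\epsilon u^{-r}(M_Y(\tau)x)|_X$. Differentiating Lemma \ref{lem:loc} in $\tau$ gives
\begin{equation}\label{E:factor}
m(\tau)=M^N(\sigma(\tau))\,P(\tau).
\end{equation}
Here $P(\tau)$ has entries in $\cR_+[[\tau]]$, and $\sigma(\tau)\in H[[\tau]]$ is congruent to $\tau|_X$ modulo $\fq$. Apply $z\partial_b$ to (\ref{E:factor}), use (\ref{E:QDE}) on both sides, and cancel $M^N$. The result is
\[
P(\tau)(b*_\tau x)=(\partial_b\sigma)*^N_{\sigma(\tau)}P(\tau)x+z\,(\partial_bP(\tau))x.
\]
Define
\[
\circ=*^N_{\sigma(0)},\qquad \bar b=\partial_b\sigma|_{\tau=0},\qquad \Psi=P(0)|_{z=0}.
\]
Setting $\tau=0$ and $z=0$ proves (1). Modulo $\fq$ we have $\sigma(0)\equiv0$, and both $M_Y(0)$ and $M^N(\sigma(0))$ are the identity. This proves (2).

\subsection{The Chevalley recursion}
From now on $\tau=0$, and we drop it from the notation. Write $m=\sum_dm_dq^d$; the constant term is (\ref{E:m0}). Let $f$ be the scalar of Corollary \ref{cor:chev} for $X\subset Y$, and let $g\in\hbar\,\fq\,\Q[[q]]$ be the solution of $Dg=f$.

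\begin{lem}\label{lem:limit}
We have $m=e^{g/z}M_X\,\pr+O(u^{-1})$.
\end{lem}

\begin{proof}
Restrict the equation (\ref{E:div}) for $Y$ to $X$ and use Corollary \ref{cor:chev}. This gives
\begin{equation}\label{E:ode}
(zD+\la)\,m=m\,(u|v'|+C).
\end{equation}
The class $\la$ on the left lives on $X$, and does not involve $u$. For $d\ne0$ we obtain the recursion
\begin{equation}\label{E:rec}
(|d|z+\la)\,m_d-m_d\,(u|v'|+C_0)=\sum_{0\neq e\le d}m_{d-e}C_e.
\end{equation}
Let $\Pi=\iota\,\pr$, and write $m_d=n\,(\Pi+u^{-1}(1-\Pi))$. Since $\Pi\,|v'|=0$, the left side of (\ref{E:rec}) is a linear function of $n$ with regular coefficients. At $u=\infty$ this function is
\begin{equation}\label{E:lin}
n\longmapsto(|d|z+\la)\,n\,\Pi-n\,|v'|-n\,\Pi\,C_0.
\end{equation}

We claim that (\ref{E:lin}) is invertible over $\K(z)$. Let $n$ be in its kernel. Compose with $\iota$ on the right, and use $\pr\,C_0\,\iota=\la$, to get
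\[
|d|z\,(n\iota)+[\la,n\iota]=0.
\]
As $z$ is transcendental over $\K$, this forces $n\iota=0$. Then $n|v'|=0$, and so $n=0$ because $|v'|$ is invertible on the kernel of $\pr$. This proves the claim.

By induction on $|d|$, the right side of (\ref{E:rec}) is regular, and therefore so is $n$. Hence $m=m^\infty\,\pr+O(u^{-1})$ for an operator $m^\infty\equiv1 \bmod\fq$ which is independent of $u$. Compose (\ref{E:ode}) with $\iota$ and let $u\to\infty$. By Corollary \ref{cor:chev},
\[
(zD+\la)\,m^\infty=m^\infty\,\big((\la\,*_X)+f\big).
\]
This equation has only one solution with constant term $1$, again because $|d|z+[\la,\cdot\,]$ is invertible for $d\neq0$. By (\ref{E:div}), the operator $e^{g/z}M_X$ is such a solution.
\end{proof}

\subsection{Proof of Proposition \ref{prop:compare}(3)}
Write $M^N(\sigma)=1+\sum_{d\ne0}U_dq^d$ and $P\iota=\sum_dp_dq^d$. The $U_d$ have entries in $\cR_-$, and the $p_d$ have entries in $\cR_+$. The operator $p_0=m_0\iota=1+O(u^{-1})$ is independent of $z$. For $d\ne0$, equation (\ref{E:factor}) reads
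\begin{equation}\label{E:birk}
U_d\,p_0+p_d=m_d\,\iota-\sum_{e\le d,\ e\ne0,d}U_e\,p_{d-e}.
\end{equation}
Thus $U_dp_0$ and $p_d$ are the components of the right side in $\cR_-$ and $\cR_+$.

We show by induction on $|d|$ that $p_d=O(u^{-1})$, and that $U_d$ agrees up to $O(u^{-1})$ with the coefficient of $q^d$ in $e^{g/z}M_X$. By the induction hypothesis, the sum in (\ref{E:birk}) is $O(u^{-1})$. By Lemma \ref{lem:limit}, the right side then agrees with that coefficient up to $O(u^{-1})$. The coefficient contains only negative powers of $z$, so both assertions follow. We have proved that
\begin{equation}\label{E:MN}
M^N(\sigma)=e^{g/z}M_X+O(u^{-1}).
\end{equation}

It follows that $P=M^N(\sigma)^{-1}m=\pr+O(u^{-1})$, and so $\Psi=\pr+O(u^{-1})$. Next apply (\ref{E:MN}) to the class $1$ and take the coefficient of $z^{-1}$. By (\ref{E:QDE}) we get $\sigma=g\cdot1+O(u^{-1})$. By (\ref{E:tw}), the product $\circ$ is therefore regular, and its limit is the big quantum product of $X$ at $g\cdot 1$. This product is $*_X$. \qed

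\section{The Baxter algebra and the quantum ring}\label{sec:proof}

We keep the notation of Section \ref{sec:compare}, and we now choose the additional framing. Let $n$ be the rank of $H(v,w)$, and take $w_i'=n$ for every $i\in I$.

\subsection{A characterization of multiplication operators}
The space $W'_i$ is a sum of lines with $T\times A$-weights $y_{i,j}=u+b_{i,j}$, for $1\le j\le n$. These weights are algebraically independent over the field $\F_X$ of equivariant parameters of $X$. Splitting off one such line from the framing of $Y$ gives a Seidel class $s_{i,j}\in\cH$. The vacuum component of this splitting contains $X$. By Corollary \ref{cor:seidel} and Proposition \ref{prop:compare}(2),
\begin{equation}\label{E:sbar}
\bar s_{i,j}\equiv\rho_i(y_{i,j})\mod\fq.
\end{equation}
The following statement takes the place of the characterization theorem used in \cite{IMN}.

\begin{prop}\label{prop:char}
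The classes $\bar s_{i,j}$ generate the $\Lambda$-algebra $(H,\circ)$. Consequently, a $\Lambda$-linear operator $E$ on $H$ which commutes with multiplication by every $\bar s_{i,j}$ satisfies $E(a)=E(1)\circ a$ for all $a\in H$.
\end{prop}

\begin{proof}
Fix $i$. Let $h_1,\dots,h_l$ be a basis of the $\F_X$-span of the coefficients of $\rho_i(y)$ at $y=\infty$; note that $l\le n$. Then $\rho_i(y)=\sum_kf_k(y)h_k$, where the $f_k\in\F_X(y)$ are linearly independent over $\F_X$. Since the $y_{i,j}$ are independent variables, the determinant of $(f_k(y_{i,j}))_{1\le j,k\le l}$ is nonzero. Hence every coefficient of $\rho_i(y)$ is an $\LL$-linear combination of the classes $\rho_i(y_{i,j})$.

By Lemma \ref{lem:classical} and (\ref{E:sbar}), the residues of the $\bar s_{i,j}$ generate $H/\fq H$. Nakayama's lemma gives the first statement. An operator $E$ as in the second statement is then linear over $(H,\circ)$, so $E(a)=E(a\circ1)=a\circ E(1)$.
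\end{proof}

\subsection{Descent of the transfer matrices}
Fix a vertex, and let $\sB^X$ and $\sB^Y$ be its transfer matrices on $H$ and $\cH$. The map $\Psi$ is surjective, because $\Psi\iota=1+O(u^{-1})$ is invertible.

\begin{lem}\label{lem:descent}
The operator $\sB^Y$ preserves the kernel of $\Psi$.
\end{lem}

\begin{proof}
Let $s$ be the Seidel class of the splitting $W'\oplus W$, so that $s\,*_Y$ is the operator $\sK=q^{v'}R(u)$. It commutes with $\sB^Y$. It is therefore enough to prove that
\[
\ker\Psi=\{x\in\cH\mid \sK^kx\to0\text{ in the $\fq$-adic topology}\}.
\]
We have $\Psi(\sK x)=\bar s\circ\Psi(x)$. By Corollary \ref{cor:seidel}, the residue of $\bar s$ is $\prod_{i,j}\rho_i(y_{i,j})$, so $\bar s$ is a unit of $(H,\circ)$. If $\sK^kx\to0$, then $\Psi(x)=\bar s^{-k}\circ\Psi(\sK^kx)$ lies in $\fq^lH$ for every $l$, and so it vanishes.

Conversely, $\ker\Psi$ is stable under $\sK$. Let $x\in\ker\Psi$. By (\ref{E:m0}) we have $\pr\,R(u)x\equiv0$ modulo $\fq$. Since $\sK\equiv\iota\,\pr\,R(u)$, it follows that $\sK x\in\ker\Psi\cap\fq\cH$. This intersection equals $\fq\ker\Psi$, because $\ker\Psi$ is a direct summand of $\cH$. By induction, $\sK^kx\in\fq^k\ker\Psi$.
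\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
By Lemma \ref{lem:descent} there is an operator $\bar\sB$ on $H$ with $\bar\sB\,\Psi=\Psi\,\sB^Y$. By Corollary \ref{cor:seidel}, $\sB^Y$ commutes with multiplication by each $s_{i,j}$. By Proposition \ref{prop:compare}(1) and the surjectivity of $\Psi$, the operator $\bar\sB$ commutes with multiplication by each $\bar s_{i,j}$. Proposition \ref{prop:char} now gives
\begin{equation}\label{E:final}
\bar\sB(a)=\bar\sB(1)\circ a\qquad(a\in H(v,w)).
\end{equation}
On the other hand, Lemma \ref{lem:commute} and Proposition \ref{prop:compare}(3) give
\[
\bar\sB=\Psi\,\sB^Y\iota\,(\Psi\iota)^{-1}=\pr\,(1\otimes\sB^X)\,\iota+O(u^{-1})=\sB^X+O(u^{-1}).
\]
Letting $u\to\infty$ in (\ref{E:final}), we obtain $\sB^X(a)=\sB^X(1)*_Xa$. This identity no longer involves the additional framing. Its expansion at $\zeta=\infty$ is statement (a).

By (a), every element $E$ of $\cB(v,w)$ is quantum multiplication by $E(1)$. So $E\mapsto E(1)$ is an injective homomorphism of $S[[q]]$-algebras. By Lemma \ref{lem:classical}, the subalgebra generated by the $E_{i,k}(1)$ with $1\le k\le v_i$ surjects onto $QH_T^*(X)/\fq$. The module $QH_T^*(X)$ is finite over $S[[q]]$, and $\fq$ lies in the Jacobson radical of $S[[q]]$. By Nakayama's lemma the subalgebra is all of $QH^*_T(X)$. This proves (b). \qed

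\begin{remark}
The theorem gives a procedure for computing any quantum product. Choose monomials in the $E_{i,k}$ whose values at $1$ form a basis modulo $\fq$. Then $a\,*$ is the unique linear combination of these monomials whose value at $1$ is $a$. For a Dynkin quiver the sum over $d$ in (\ref{E:B}) is finite, so the procedure expresses all structure constants as rational functions of $q$.
\end{remark}

\section{A quantum ring which is not generated by divisors}\label{sec:E8}

In this section we prove Theorem \ref{thm:E8}, independently of Theorem \ref{thm:main}. The $E_8$ diagram is the chain $1,3,4,5,6,7,8$, with the vertex $2$ joined to $4$. For the given $v$, the Cartan matrix sends $v$ to $w=\delta_6$. In other words $\sum v_k\alpha_k$ is the fundamental weight $\omega_6$. Hence $\dim X=2v_6-v_6=12$.

For a vertex $k$, put $\widetilde V_k=W_k\oplus\bigoplus_{l}V_l$, where $l$ runs over the neighbours of $k$. Then $\dim\widetilde V_k=2v_k$. With suitable signs, the maps leaving and entering $V_k$ form a sequence
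\[
V_k\xrightarrow{\ a\ }\widetilde V_k\xrightarrow{\ b\ }V_k,
\]
and the moment map equation at $k$ is $ba=0$. The equations at the other vertices involve $a$ and $b$ only through $ab$.

\subsection{An automorphism of $X$}
Write $\cM_\theta$ for the quiver variety with the same $v,w$ and with a stability parameter $\theta$ lying on no root hyperplane. The variety $X$ corresponds to one Weyl chamber. We use the reflection functors of Maffei \cite{Ma} and Nakajima \cite{N2}. As $\dim\widetilde V_k=2v_k$, the functor at $k$ preserves $v$, and it is an isomorphism $\cM_\theta\to\cM_{s_k\theta}$. It keeps all data away from $k$, and replaces $(V_k,a,b)$ by a triple $(V_k',a',b')$. This triple is characterized by $a'b'=ab$ and the exactness of
\[
0\to V_k'\xrightarrow{a'}\widetilde V_k\xrightarrow{b}V_k\to0
\qquad\text{or}\qquad
0\to V_k\xrightarrow{a}\widetilde V_k\xrightarrow{b'}V_k'\to0,
\]
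according to the sign of $\theta_k$. The tautological bundles form the same exact sequence.

\begin{lem}\label{lem:aut}
There is an automorphism $\gamma$ of $X$ which commutes with $T$ and satisfies
\[
\gamma^*\ch_j(\cV_k)=(-1)^{j+1}\ch_j(\cV_k)\qquad(k\in I,\ j\ge1)
\]
in the ordinary cohomology $H^*(X;\Q)$.
\end{lem}

\begin{proof}
For $j\ge1$, consider the class $\xi_j=\sum_k\ch_j(\cV_k)\otimes\alpha_k$ with values in the root lattice. By the exact sequence, the reflection functor at $k$ pulls $\xi_j$ back to $s_k\xi_j$. The longest element of the Weyl group of $E_8$ is $-1$. Composing reflection functors along a reduced word for it, we get an isomorphism $\cM_\theta\to\cM_{-\theta}$ which pulls $\xi_j$ back to $-\xi_j$.

Now dualize $V$ and $W$, and replace each map by the transpose of its opposite. This transposes the moment map and reverses the stability condition. It gives an isomorphism $\cM_{-\theta}\to\cM_\theta$ which pulls $\xi_j$ back to $(-1)^j\xi_j$. Let $\gamma$ be the composite of the two isomorphisms.

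Both constructions commute with the action of $\C^*$ which scales all the linear maps simultaneously. Since the diagram is a tree and $\dim W=1$, the first two factors of $T$ act by scalar gauge transformations, and hence trivially on $X$. So $T$ and the scaling action have the same image in $\mathrm{Aut}(X)$, and $\gamma$ commutes with $T$.
\end{proof}

\subsection{A nonzero class}

\begin{lem}\label{lem:ch2}
The variety $X$ is nonempty, and $\ch_2(\cV_k)\ne0$ in $H^4(X;\Q)$ for every vertex $k$.
\end{lem}

\begin{proof}
The highest root $\alpha_{\max}$ has coordinates $(2,3,4,6,5,4,3,2)$, so $2\alpha_{\max}\le\omega_6$ in the dominance order. Thus $2\alpha_{\max}$ is a weight of the irreducible representation with highest weight $\omega_6$. So is its Weyl conjugate $2\alpha_k$. By Nakajima's theorem \cite[\S10]{N1}, the $2\alpha_k$-weight space is the middle homology of $\cM(v-2\delta_k,w)$. This variety is therefore nonempty.

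Choose one of its points $V'$, with maps $a:V_k'\to\widetilde V_k$ and $b:\widetilde V_k\to V_k'$. By stability $b$ is surjective, so $\dim\ker b=v_k+2$. Since $\dim\mathrm{im}\,a\le v_k-2$, we can fix a subspace $U_0$ of dimension $v_k-2$ with $\mathrm{im}\,a\subset U_0\subset\ker b$. The subspaces $U$ of dimension $v_k$ with $U_0\subset U\subset\ker b$ form a Grassmannian $\mathrm{Gr}(2,4)$.

For such a $U$, replace $V_k'$ by $V_k=\widetilde V_k/U$. Replace $b$ by the projection, and $a$ by the composite $V_k\to V_k'\to\widetilde V_k$. Then $ba=0$ still holds and $ab$ is unchanged, so the moment map equations are satisfied. The subrepresentation generated by $W$ maps onto $V'$. It therefore contains $V_l$ for all $l\ne k$, and then it contains $V_k$ as well. So the new representation is stable.

We obtain a morphism $\mathrm{Gr}(2,4)\to X$. It pulls $\ch_2(\cV_k)$ back to $-\ch_2(U/U_0)=c_2-c_1^2/2$, where $c_1,c_2$ are the Chern classes of the tautological bundle $U/U_0$. This class is nonzero, because $c_1^2$ and $c_2$ form a basis of $H^4(\mathrm{Gr}(2,4);\Q)$.
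\end{proof}

\subsection{Proof of Theorem \ref{thm:E8}}
By Lemma \ref{lem:aut} and Theorem \ref{thm:MN}, $\gamma$ acts trivially on $H^2(X;\Q)$. It therefore preserves the weights $\tilde q^\beta$. Since it commutes with $T$, it induces an $S[[q]]$-algebra automorphism $\gamma^*$ of $QH^*_T(X)$. By Lemmas \ref{lem:aut} and \ref{lem:ch2}, $\gamma^*$ is not the identity.

Let $c\in H^2_T(X)$. Then $\gamma^*c-c$ lies in $H^2_T(pt)$. Restrict this difference to one point in each component of $X^T$ and add the results. The sum is zero, because $\gamma$ permutes these finitely many components. Hence $\gamma^*c=c$.

After any extension of scalars to a field containing $S[[q]]$, the subalgebra generated by $H^2_T(X)$ lies in the invariants of $\gamma^*$, so it is proper. If the divisor operators had simple joint spectrum, a generic linear combination of them would have $\mathrm{rank}\,H(v,w)$ distinct eigenvalues. It would then generate the whole algebra, which is a contradiction. \qed

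\appendix
\section{Localization at the vacuum component}\label{app}

Here we prove Lemma \ref{lem:loc}, following \cite{Gi1,Br}. The sum in (\ref{E:J}) for $Y$ is a push-forward along the evaluation map at the last marked point $p$. We compute it by virtual localization \cite{GP} with respect to $A$, keeping all classes $T$-equivariant. After restriction to $X$, only the fixed loci on which $p$ maps to $X$ contribute.

An irreducible component of an $A$-fixed stable map either maps into $Y^A$, or covers the closure of a one-dimensional orbit. In the second case we call it an {\em edge}; its special points lie over the two ends of the orbit. There are two kinds of fixed loci.

Suppose first that $p$ lies on an edge. Then the cotangent line at $p$ has nonzero $A$-weight. So $1/(z-\psi)$ expands in powers of $u^{-1}$ with coefficients polynomial in $z$. Define $t(-z)$ to be $\tau|_X$ plus the sum of all contributions of this first kind. An edge has nonzero degree, so $t\equiv\tau|_X$ modulo $\fq$, and $t$ has coefficients in $\cR_+[[\tau]]$.

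Suppose next that $p$ lies on a component which maps into $X$. Let $C_0$ be the largest connected union of such components containing $p$. The rest of the curve consists of trees, each attached to $C_0$ by an edge. Cut the curve at the attaching nodes, and mark the resulting points. Then $C_0$ becomes a stable map to $X$, and each tree becomes a fixed map of the first kind. Conversely, any such data can be glued.

By the normalization sequence, the virtual class of this fixed locus is the product of the virtual classes of the pieces, pulled back along the diagonals of $X$. Its virtual normal bundle is the sum of the following terms:
\begin{enumerate}
\item the class $R\pi_*f^*N$ on $C_0$;
\item the virtual normal bundles of the trees;
\item for each attaching node, the class $-N$ and the line which smooths the node.
\end{enumerate}
The smoothing line has Euler class $-\psi-\psi'$, where $\psi$ and $\psi'$ are the cotangent classes at the node on $C_0$ and on the tree. Thus each node gives a factor $e(N)/(-\psi-\psi')$.

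In a contribution of the first kind the corresponding factor is $e(N)/(z-\psi')$, where $e(N)$ comes from pushing forward to $Y$ and restricting to $X$. So a tree inserts on $C_0$ its own contribution of the first kind, evaluated at $z=-\psi$. An original marked point on $C_0$, other than $p$, inserts $\tau|_X$. Together these insertions add up to $t(\psi)$.

Term (1) turns the integral over the moduli of $C_0$ into a twisted invariant. The factor $e(N)$ at $p$ turns the dual basis of $X$ into the dual basis for the twisted pairing. Hence the loci of the second kind contribute
\[
\sum_{n,\beta,\mu}\frac{\tilde q^\beta}{n!}
\Big\langle t(\psi),\dots,t(\psi),\frac{\phi_\mu}{z-\psi}\Big\rangle^N_{0,n+1,\beta}\phi^\mu .
\]
Adding $z+t(-z)$, we obtain $J_Y(\tau)|_X=J^N(t)$. \qed

\end{document}
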